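# Reconstructing ROABPs in an Unknown Order in Almost Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the reconstruction of Read-once Oblivious Algebraic Branching Programs (ROABPs) when the variable order is not known. Suppose that an $n$-variate polynomial $f$ of individual degree $d$ has an ROABP of width $w$ in some order. Given black-box access to $f$, our randomized algorithm outputs an algebraic circuit for $f$ in time
$$\mathrm{poly}(n,d)\cdot w^{O((\log\log w)^2)}.$$
The guarantee holds in the worst case, over large enough fields of any characteristic. The running time is polynomial for all $w\le n^{1/(\log\log n)^2}$, and is $n^{O((\log\log n)^2)}$ when $d$ and $w$ are polynomial in $n$.

Finding an optimal order is NP-hard, and the algorithm never looks for one. It instead uses unbalanced evaluation matrices that reveal low rank whatever the hidden order is. A container argument turns the resulting identities into a small set of evaluations from which all the others can be computed.

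## 1 Introduction

An ROABP of width $w$ in the order $\sigma$ expresses a polynomial as a product
$$f(\mathbf x)=M_1(x_{\sigma(1)})\,M_2(x_{\sigma(2)})\cdots M_n(x_{\sigma(n)}).$$
Each $M_i$ is a matrix of univariate polynomials with at most $w$ rows and at most $w$ columns, $M_1$ is a row, and $M_n$ is a column. ROABPs are the algebraic counterpart of ordered binary decision diagrams, and are known in numerical analysis as tensor trains.

When $\sigma$ is given, an ROABP can be learned from a black box in randomized polynomial time [BBBKV00, KS06]. This underlies the learning algorithms for depth-3 powering circuits and set-multilinear depth-3 circuits. However, the algorithm needs the order, since a wrong order can increase the width exponentially.

Bhargava, Dutta, Ghosh and Tengse [BDGT24] asked whether ROABPs can be learned without this information, and approached the question through *order-finding*. They showed that finding an optimal order is NP-hard. They also gave an algorithm that takes time $2^n\cdot\mathrm{poly}(n,d,w)$ in the worst case, and is much faster on generic inputs. Ramya and Shastri [RS25] later showed that approximating the optimal width within any constant factor is NP-hard.

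These hardness results concern learners that must output an ROABP. They leave the following question open.

**Question 1.1.** Given black-box access to a polynomial that has a small ROABP in an unknown order, how quickly can we find *some* small circuit for it?

### 1.1 Our Results

We show that this can be done in almost polynomial time.

**Theorem 1.2.** There is a randomized algorithm with the following guarantee. It is given $n$, $d$, $w\ge4$, and black-box access to a polynomial $f\in\mathbb F[x_1,\dots,x_n]$ of individual degree at most $d$ that has an ROABP of width at most $w$ in some order. With probability at least $2/3$, it outputs a division-free algebraic circuit computing $f$. Its running time, and hence the size of the circuit, is
$$(nd)^{O(1)}\cdot w^{O((\log\log w)^2)}.$$
The field may have any characteristic, provided that its size is at least a fixed polynomial in this bound.

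Field operations and queries have unit cost. Over a smaller field it suffices, as usual, that the black box can be queried over an extension. The output can be checked against the black box by a randomized identity test. Hence the error can be reduced by repetition, and an unknown $w$ can be handled by doubling.

**Corollary 1.3.** ROABPs in an unknown order can be reconstructed in randomized time $\mathrm{poly}(n,d)$ when $w\le n^{1/(\log\log n)^2}$. For $d,w\le\mathrm{poly}(n)$, they can be reconstructed in randomized time $n^{O((\log\log n)^2)}$.

We do not reach polynomial time for all polynomial widths, and we have not optimized the constants in the exponents.

The theorem also allows some dynamic programs to be simulated without the order that they depend on. A graph has *linear mim-width* at most $t$ if its vertices can be ordered so that no bipartite graph between a prefix and its complement has an induced matching with more than $t$ edges.

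**Corollary 1.4.** For fixed $t$, the independent sets of an $n$-vertex graph of linear mim-width at most $t$ can be counted exactly in randomized time $n^{O((\log\log n)^2)}$, without being given the order.

### 1.2 Ideas behind our proofs

#### Carrying a table of evaluations

We keep a table of the values of $f$ at a current point and at some fixed perturbations of it. Suppose that the values at all further perturbations are rational functions of this table. Then we can move the current point one coordinate at a time, updating the table as we go. Starting from a random point, whose table we obtain by queries, we reach the formal point $\mathbf x$. This gives a circuit for $f$.

The rational functions come from vanishing minors of evaluation matrices. If a perturbation touches more than $O(\log w)$ variables, we can find a low-rank partition of these variables by brute force and eliminate the perturbation. This leaves a table of size $n^{O(\log w)}$, which is our baseline. The main work is to get below this quasi-polynomial size.

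#### Finding low rank without finding a partition

To shrink the table we need identities among perturbations of far fewer than $\log w$ variables. Such identities may involve $w^{\Omega(1)}$ variables in total, so we can no longer try all partitions.

We use an unbalanced matrix. A row perturbs $k$ variables from a large set, and a column perturbs $27k$ variables from a much smaller set. Consider the rows that lie inside an interval $I$ of the hidden order. On these rows, a column lies in a space of dimension at most $w^2$ that depends only on the part of the column inside $I$. For most columns this part is short, and there are few short parts because the column variables come from a small set. The remaining columns have many variables inside $I$. For a suitable $I$, they are rarer than the rows that lie inside $I$.

So there is a set of rows whose rank is less than half its size. Matroid partition finds such a set in polynomial time. It need not correspond to any interval, but it always gives a valid identity.

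#### From identities to a small table

Within a set of $s$ variables, these identities handle all but a polynomially small fraction of the $28k$-subsets, where $k\approx\log w/\log s$. They replace the variables of such a subset by variables from a fixed *helper set* of size at most $\sqrt s$.

A perturbation to which no identity applies lies in one of $\mathrm{poly}(s,w)$ *containers*, each of size at most $s^{1-\gamma}$ for a constant $\gamma>0$. We recurse on the helper set and on the containers. The recursion has doubly logarithmic depth, which gives one $\log\log$ factor in the exponent. The second factor arises because each level works with the whole table of its helper set.

## 2 Related works

**Learning ROABPs.** The known-order algorithms are due to Beimel et al. [BBBKV00] and Klivans and Shpilka [KS06]. Forbes and Shpilka [FS13] gave a deterministic quasi-polynomial version, and Kaplan, Shpilka and Tal [KST26] also allow a list of candidate orders. The closest work to ours is [BDGT24]. For generic inputs it finds an order in time $n^{O(\log_{d+1}w)}\cdot\mathrm{poly}(d,w)$. We know of no published worst-case learner for an unknown order that is faster than its $2^n\cdot\mathrm{poly}(n,d,w)$ algorithm.

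**Identity testing.** Quasi-polynomial hitting sets are known in an unknown order [FSS14, AGKS15]. They determine $f$, but do not by themselves provide a way to evaluate it. Section 4 adapts the ideas of rank concentration [ASS13, FSS14] and of cone size and cone-closed bases [FGS18] from this line of work.

**Sources of the other ideas.** Using variable sets of very different sizes to force a rank deficiency is inspired by the lopsided measure of Limaye, Srinivasan and Tavenas [LST21]. Searching for a subspace that contains more than its share of vectors is the principle behind robust subspace recovery [HM13]. Section 6 uses an elementary form of the hypergraph container method [BMS15, ST15]. Corollary 1.4 combines learning with downward self-reducibility, following Impagliazzo and Wigderson [IW01], and uses a standard bound on neighbourhoods across a cut [BV13].

## 3 Preliminaries

### Notation

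Logarithms are to base 2. We fix $f$ as in Theorem 1.2, together with an order $\sigma$ in which it has width at most $w$. We call $\sigma$ the *hidden order*. An *interval* of $Y\subseteq[n]$ is a set of elements that are consecutive when $Y$ is sorted by $\sigma$.

### 3.1 Basics about ROABPs and patterns

**Fact 3.1.** If $I$ is an interval of $[n]$, then $f=\sum_{\nu=1}^{w^2}\varphi_\nu\psi_\nu$, where each $\varphi_\nu$ depends only on $\mathbf x_I$ and each $\psi_\nu$ only on the other variables. If $I$ is a prefix, then $w$ terms suffice.

*Proof.* Take the $\varphi_\nu$ to be the entries of the product of the matrices that read $I$. ∎

Fix a nonzero $g\in\mathbb F$ such that $1,g,\dots,g^d$ are distinct. At most $d^2$ nonzero elements fail this condition, so $g$ can be found by trial.

**Definition 3.2 (Patterns).** A *pattern* is a vector $e\in\mathbb N^n$. Let $\tau^e$ be the automorphism of $\mathbb F(\mathbf x)$ that sends each $x_i$ to $g^{e_i}x_i$, and write $f_e=\tau^ef$. The *cone size* of $e$ is $\mathrm{cs}(e)=\prod_i(e_i+1)$, and $e$ is *small* if $\mathrm{cs}(e)\le w^4$. A pattern is *on $Y$* if its support is contained in $Y$.

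We identify a set $S\subseteq[n]$ with its indicator pattern. We write $\mathbf 1_i$ for the $i$th unit vector, and $e_Y$ for the part of $e$ on $Y$. Note that $f_0=f$, and that each $f_e$ can be evaluated with one query.

**Observation 3.3.**

1. There are $\mathrm{cs}(e)$ patterns $u\le e$, and $|\mathrm{supp}(e)|\le\log\mathrm{cs}(e)$. Also, $\mathrm{cs}(e+e')\le\mathrm{cs}(e)\,\mathrm{cs}(e')$.
2. At most $c^2\,2^{|Y|}$ patterns on $Y$ have cone size at most $c$.

*Proof.* The first item is immediate. The number in the second item is at most $\sum_{e\text{ on }Y}(c/\mathrm{cs}(e))^2=c^2(\pi^2/6)^{|Y|}$. ∎

### 3.2 Derivations

**Definition 3.4 (Derivation).** Let $\mathcal P$ be a set of patterns. A *derivation of $e$ from $\mathcal P$* is an algebraic circuit with divisions, whose inputs are $x_1,\dots,x_n$ and one input for each $b\in\mathcal P$. When the input for each $b$ receives $f_b$, the output must be $f_e$. Every divisor must then be a nonzero polynomial of degree at most $nd$ times the size of the circuit.

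Derivations can be composed. They can also be *shifted*. Applying $\tau^u$ to a derivation of $e$ from $\mathcal P$ gives a derivation of $e+u$ from $\{b+u:b\in\mathcal P\}$. The only change to the circuit is that each input $x_i$ is multiplied by $g^{u_i}$.

All our divisions come from the following formula.

**Lemma 3.5 (Skeleton formula).** Let $M$ be a matrix of rank $\rho$, with a nonsingular $\rho\times\rho$ submatrix $M[I,J]$. For $i\notin I$ and $j\notin J$,
$$M[i,j]=-\det\begin{pmatrix}M[I,J]&M[I,j]\\ M[i,J]&0\end{pmatrix}\Big/\det M[I,J].$$

*Proof.* The minor on rows $I\cup\{i\}$ and columns $J\cup\{j\}$ vanishes. Separate its corner entry. ∎

Determinants have efficiently constructible division-free circuits of polynomial size [Ber84]. So the formula has size polynomial in $\rho$, and uses one division.

**Linear algebra over $\mathbb F(\mathbf x)$.** All ranks are taken over $\mathbb F(\mathbf x)$. The entries of our matrices are polynomials of degree at most $nd$ that we can evaluate. We compute ranks and nonsingular submatrices by substituting a fresh random point, with coordinates from a large set $\Omega\subseteq\mathbb F\setminus\{0\}$. We treat these computations as exact, and bound the error in Section 7.2 using the Schwartz–Zippel lemma.

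We also use Edmonds' matroid partition algorithm [Edm65] in the following form.

**Theorem 3.6 (Edmonds).** Given a rank oracle for a matroid, one can decide in polynomial time whether some set $U$ satisfies $|U|>2\,\mathrm{rank}(U)$, and find such a set if one exists.

## 4 Reducing to small patterns

We first bound the exponent of a single variable.

**Lemma 4.1.** For each $i\in[n]$, we can find in time $\mathrm{poly}(n,d,w)$ an integer $r_i\le w^2$ and a derivation of $r_i\mathbf 1_i$ from $\{j\mathbf 1_i:0\le j<r_i\}$.

*Proof.* By Fact 3.1, the univariates obtained from $f$ by fixing all variables other than $x_i$ span a space of dimension at most $w^2$. Interpolate $w^2$ random such restrictions $q_1,\dots,q_{w^2}$. As long as they do not span the space, the next one lies outside their span unless a nonzero polynomial of degree at most $nd$ vanishes at the random point. So, with high probability, $f=\sum_\nu q_\nu(x_i)\psi_\nu$ with each $\psi_\nu$ free of $x_i$.

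Consider the matrix with entries $q_\nu(g^jx_i)$, with rows $j=0,\dots,w^2$ and columns $\nu\in[w^2]$. Let $r_i$ index the first row that lies in the span of the earlier rows. Keep rows $0,\dots,r_i$, and append the column $(f_{j\mathbf 1_i})_j$. This column is a linear combination of the others, so the rank is still $r_i$. Apply Lemma 3.5 to its last entry, using a nonsingular submatrix in the first $r_i$ rows and the original columns. The entries $q_\nu(g^jx_i)$ are computed from the input $x_i$. ∎

**Lemma 4.2.** Given a pattern $e$ of cone size $c$, we can find in time $\mathrm{poly}(n,d,w,c)$ a derivation of $e$ from at most $c^3$ small patterns on $\mathrm{supp}(e)$.

*Proof.* By Observation 3.3, at most $c^3$ patterns on $\mathrm{supp}(e)$ have cone size at most $c$. It suffices to derive each such pattern $a$ that is not small from patterns on $\mathrm{supp}(a)$ of strictly smaller cone size. We then compose these derivations in increasing order of cone size, computing each pattern once.

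If $a_i\ge w^2$ for some $i$, shift the derivation of Lemma 4.1 by $a-r_i\mathbf 1_i$. So assume that $a_i+1\le w^2$ for all $i$.

Call a partition $\mathrm{supp}(a)=L\sqcup R$ *good* if it satisfies the following two conditions.

- Both $\mathrm{cs}(a_L)$ and $\mathrm{cs}(a_R)$ exceed $w$.
- Let $M$ be the matrix $(f_{u+v})$, where $u$ and $v$ range over the patterns of cone size at most $w$ on $L$ and on $R$, respectively. Adding the row $a_L$ and the column $a_R$ does not increase the rank of $M$.

For a good partition, Lemma 3.5 derives $a$ from patterns of the forms $a_L+v$, $u+a_R$ and $u+v$. Each of these has cone size less than $\mathrm{cs}(a)$. There are at most $c$ partitions, and each can be tested in time $\mathrm{poly}(n,d,w,c)$. It remains to show that a good partition exists.

Let $L$ be the shortest initial segment of $\mathrm{supp}(a)$, in the hidden order, with $\mathrm{cs}(a_L)>w$. Then $\mathrm{cs}(a_L)\le w^3$, and hence $\mathrm{cs}(a_R)>w$.

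Consider the infinite matrix $(f_{u+v})$ indexed by all patterns $u$ on $L$ and $v$ on $R$. By Fact 3.1, its entries have the form $\sum_{\nu\le w}(\tau^u\varphi_\nu)(\tau^v\psi_\nu)$, so its rank is at most $w$. Order its rows in graded lexicographic order, and call a row *new* if it is not in the span of the earlier rows. The new rows form a basis of the row space, so there are at most $w$ of them.

Suppose that row $u$ is a combination of earlier rows. Applying $\tau^{u'}$, for any $u'$ on $L$, shows that row $u+u'$ is also a combination of earlier rows. So the new rows form a downward closed set of size at most $w$, and each of them has cone size at most $w$. The same argument applies to the columns. Therefore $M$ already has the rank of the infinite matrix, and the partition is good. ∎

## 5 Finding identities without the order

This section contains the main step. Fix an integer $k\ge1$ and a power of two $m$, and set $K=28k$ and $h=m^{27}$. We assume that
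$$m\ge K^{100}\qquad\text{and}\qquad m^k\ge w^2.\tag{5.1}$$

**Lemma 5.1 (Window lemma).** Given $Y\subseteq[n]$ of size $h$, we can find in expected time $(nd\,h^K)^{O(1)}$:

- a family of at most $m^{-k}\binom hK$ *exceptional* $K$-subsets of $Y$;
- for every non-exceptional $K$-subset $S\subseteq Y$, a derivation of $S$ from the $K$-subsets of $Y$ other than $S$, of size $h^{O(K)}$.

The derivations of different sets may refer to one another. This will be harmless, since Section 6 uses only one derivation from each window $Y$.

### 5.1 Rows of low rank give a derivation

**Lemma 5.2.** Let $(A_1,B_1),\dots,(A_t,B_t)$ be pairs of subsets of $[n]$. Suppose that the $A_i$ are distinct, the $B_i$ are distinct, and $\bigcup_iA_i$ is disjoint from $\bigcup_iB_i$. Let $M[i,j]=f_{A_i\cup B_j}$.

If some set of rows of $M$ has rank less than half its size, then we can find in time $\mathrm{poly}(n,d,t)$ an index $i$ and a derivation of $A_i\cup B_i$. The derivation has size $\mathrm{poly}(t)$, and uses only sets $A_l\cup B_j$ different from $A_i\cup B_i$.

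*Proof.* Use Theorem 3.6 to find such a set $U$ of rows. The square submatrix $M[U,U]$ has rank $\rho<|U|/2$. Choose a nonsingular $\rho\times\rho$ submatrix $M[I,J]$ of it, and an index $i\in U\setminus(I\cup J)$. Apply Lemma 3.5 to the entry $(i,i)$ of $M[U,U]$. By the hypotheses, different positions of $M$ correspond to different sets. ∎

### 5.2 Choosing an interval

The next lemma is used only in the analysis.

**Lemma 5.3.** Let $E$ be a family of $\delta\binom hK$ subsets of $Y$ of size $K$, where $\delta>0$. Choose $S\in E$ uniformly, and then a uniformly random $k$-subset $A$ of $S$. For an interval $I$ of $Y$, define
$$\alpha(I)=\Pr[A\subseteq I],\qquad\beta(I)=\Pr\big[\,|S\cap I|\ge14k\,\big].$$
Then some interval $I$ satisfies $\alpha(I)\ge8\beta(I)$ and $\alpha(I)\ge\delta\,2^{-2K}$.

*Proof.* We build intervals $Y=I_0\supset I_1\supset\cdots$ with $|I_\ell|=h/2^\ell$ and $\beta(I_\ell)\ge2^{-7k\ell}$.

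A uniformly random $K$-subset of $Y$ has at least $14k$ elements in $I_\ell$ with probability at most $2^K2^{-14k\ell}$. Thus $\beta(I_\ell)\le\delta^{-1}2^K2^{-14k\ell}$, and every interval in the sequence satisfies
$$2^{-7k\ell}\ge\delta\,2^{-K}.\tag{5.2}$$

Given $I_\ell$, split it into two equal intervals. This is possible because $h$ is a power of two and $|I_\ell|\ge14k$. One half $I$ satisfies $\Pr[|S\cap I|\ge7k]\ge\beta(I_\ell)/2$. Conditioned on this event, $A\subseteq I$ with probability at least $(6k/28k)^k\ge5^{-k}$. Hence
$$\alpha(I)\ge\tfrac12\,5^{-k}\beta(I_\ell)\ge8\cdot2^{-7k}\beta(I_\ell).$$

If $\alpha(I)<8\beta(I)$, then $\beta(I)\ge2^{-7k}\beta(I_\ell)$, and we continue with $I_{\ell+1}=I$. By (5.2), this cannot go on forever. When it stops we have $\alpha(I)\ge8\beta(I)$, and also
$$\alpha(I)\ge2^{-7k}\,2^{-7k\ell}\ge\delta\,2^{-2K}.\qquad∎$$

### 5.3 Proof of the window lemma

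Let
$$R_1=\binom{h-m}{k},\qquad R_2=\binom{m}{27k},\qquad q=\frac1{4\max(R_1,R_2)}.$$

> **Algorithm 1: Window$(Y)$**
>
> Let $E$ be the family of all $K$-subsets of $Y$. While $|E|>m^{-k}\binom hK$, do the following.
>
> 1. Choose a uniformly random $m$-subset $Y'\subseteq Y$.
> 2. For each $S\in E$ with $|S\cap Y'|=27k$, *sample* the pair $(A,B)=(S\setminus Y',\,S\cap Y')$ independently with probability $q$.
> 3. *Retain* the sampled pairs that share neither $A$ nor $B$ with another sampled pair.
> 4. Run the algorithm of Lemma 5.2 on the retained pairs. If it derives a set, record the derivation and delete that set from $E$.
>
> Declare the sets that remain in $E$ exceptional.

*Proof of Lemma 5.1.* The output has the required properties. There are at most $h^K$ deletions, so it suffices to show that each iteration makes a deletion with probability at least $h^{-K}$.

Fix the current family $E$, of density $\delta>m^{-k}$. Let $I$ be the interval given by Lemma 5.3, and write $\alpha=\alpha(I)$ and $\beta=\beta(I)$. Call a pair $(A,B)$ *inside* if $A\subseteq I$, and *bad* if $|B\cap I|\ge14k$. Let $N_{\rm in}$ be the number of retained pairs that are inside. Let $N_{\rm bad}$ be the number of sampled pairs that are bad.

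*The rank of the inside rows.* Apply Fact 3.1 to the smallest interval of $[n]$ that contains $I$. This interval meets $Y$ exactly in $I$. For an inside row $A$ and any column $B$,
$$f_{A\cup B}=\sum_{\nu=1}^{w^2}\big(\tau^{A\cup(B\cap I)}\varphi_\nu\big)\big(\tau^{B\setminus I}\psi_\nu\big).$$
So, on the inside rows, column $B$ lies in a space of dimension at most $w^2$ that depends only on $B\cap I$. For a column that is not bad, $B\cap I$ is a subset of $Y'$ with fewer than $14k$ elements. There are at most $m^{14k}$ such subsets. The inside rows therefore have rank at most $N_{\rm bad}+w^2m^{14k}$. By Lemma 5.2, the iteration makes a deletion whenever
$$Z:=N_{\rm in}-2N_{\rm bad}-2w^2m^{14k}>0.$$

*The expectation of $Z$.* Every split of a $K$-subset of $Y$ into parts $(A,B)$ of sizes $k$ and $27k$ is equally likely to be induced by $Y'$. Each $Y'$ induces $R_1R_2$ such pairs. So the expected number of sampled pairs is
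$$\mu=q\,\delta R_1R_2=\tfrac14\,\delta\min(R_1,R_2).$$
By the same symmetry, the expected number of sampled inside pairs is $\alpha\mu$, and $\mathbb E[N_{\rm bad}]\le\beta\mu$.

Condition on $Y'$ and on a particular pair being sampled. At most $R_1+R_2$ other pairs share a part with it, so it is retained with probability at least $1-q(R_1+R_2)\ge1/2$. Using $\alpha\ge8\beta$, we get
$$\mathbb E[Z]\ge\mu\left(\frac\alpha2-2\beta\right)-2w^2m^{14k}\ge\frac{\mu\alpha}4-2w^2m^{14k}.$$

By (5.1), we have $\min(R_1,R_2)\ge(m/K)^{27k}\ge m^{26k}$ and $16\cdot2^{2K}\le m^k$. Therefore
$$\frac{\mu\alpha}4\ge\frac{\delta^2\min(R_1,R_2)}{16\cdot2^{2K}}\ge m^{23k},\qquad\text{whereas}\qquad2w^2m^{14k}\le2m^{15k}.$$
Thus $\mathbb E[Z]\ge1$. Since $Z\le h^K$ always holds, $\Pr[Z>0]\ge h^{-K}$. ∎

## 6 Helper sets and containers

We now apply the window lemma to many overlapping windows.

**Lemma 6.1.** There are absolute constants $\gamma\in(0,1)$ and $c_0$ with the following property. Given $X\subseteq[n]$ of size $s>(\log w)^{c_0}$, we can find the following in expected time $(ndsw)^{O(1)}$.

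1. An integer $K$ with $s^K\le(sw)^{O(1)}$, and a *helper set* $H\subseteq X$.
2. A family of *reducible* $K$-subsets of $X\setminus H$. Each reducible set $S$ comes with a derivation of size $(sw)^{O(1)}$ from the $K$-subsets of $H\cup S$ other than $S$.
3. A nonempty list of $(sw)^{O(1)}$ *containers* $C$, each with $H\subseteq C\subseteq X$ and $|C|\le s^{1-\gamma}$. Every subset of $X\setminus H$ that has no reducible subset lies in some container.

*Proof.* Let $m$ be the largest power of two with $m^{54}\le s$, and let $k=\lceil2\log w/\log m\rceil$. Set $K=28k$ and $h=m^{27}\le\sqrt s$. For large enough $c_0$ we have $K\le56\log w$, and (5.1) holds. Since $s\le m^{108}$ and $m^k\le mw^2$, we also have $s^K\le(sw)^{O(1)}$.

*The helper set.* Choose a uniformly random $H\subseteq X$ of size $h-K$. For each $K$-subset $S\subseteq X\setminus H$, run Window$(H\cup S)$ with fresh randomness. Call $S$ reducible if it is not exceptional in this run, and keep its derivation. Let $E$ be the family of $K$-subsets of $X\setminus H$ that are not reducible.

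Suppose that $S$ is also chosen uniformly. Conditioned on $Y=H\cup S$, the set $S$ is then a uniformly random $K$-subset of $Y$. Algorithm 1 receives only the set $Y$, so $S$ is exceptional with probability at most $m^{-k}$. By Markov's inequality, with probability at least $1/2$ we have
$$|E|\le2m^{-k}\binom sK<\theta^K,\qquad\text{where }\theta:=s\,m^{-1/28}.$$
We repeat the construction until this holds.

*The containers.* For $F\subseteq X\setminus H$ with $|F|\le K$, let $\deg(F)$ be the number of members of $E$ that contain $F$. Call $F$ *light* if $\deg(F)<\theta^{K-|F|}$. The empty set is light, and no member of $E$ is light.

For each light $F$ with $|F|<K$, define
$$D_F=\{i\in X\setminus(H\cup F):F\cup\{i\}\text{ is not light}\},\qquad C_F=H\cup F\cup D_F.$$
The sets $C_F$ are the containers, and there are at most $s^K$ of them. Double counting gives
$$|D_F|\,\theta^{K-|F|-1}\le\sum_{i\in D_F}\deg(F\cup\{i\})\le K\deg(F)<K\,\theta^{K-|F|}.$$
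So $|D_F|<K\theta\le s\,m^{-1/40}$, where the last step uses $K\le m^{1/100}$. As $m>s^{1/54}/2$, we obtain
$$|C_F|\le\sqrt s+2s^{1-1/2160}.$$
This is at most $s^{1-\gamma}$ for $\gamma=1/3000$, once $c_0$ is large enough.

Finally, suppose that $T\subseteq X\setminus H$ has no reducible subset. Let $F$ be an inclusion-maximal light subset of $T$. Every $K$-subset of $T$ belongs to $E$, and is therefore not light, so $|F|<K$. By maximality, $T\setminus F\subseteq D_F$. Hence $T\subseteq C_F$. ∎

## 7 Algorithm for reconstruction

### 7.1 Building the table

We build a tree of subsets of $[n]$ by calling the following procedure on $[n]$. Each node $X$ receives a set $\mathcal P(X)$ of small patterns on $X$, which includes the zero pattern.

> **Algorithm 2: BuildTable$(X)$**
>
> 1. If $|X|\le(\log w)^{c_0}$, make $X$ a leaf, and let $\mathcal P(X)$ consist of all small patterns on $X$.
> 2. Otherwise, apply Lemma 6.1 to $X$. The children of $X$ are the helper set $H$ and all the containers. Recurse on each child, and let $\mathcal P(X)$ be the union of $\mathcal P(C)$ over the containers $C$.

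Write $\lambda=\log\log(nw)$ and $n_j=n^{(1-\gamma)^j}$. A node at depth $j$ has size at most $n_j$, so the tree has depth $O(\lambda)$.

**Lemma 7.1.** For a node $X$ at depth $j$, both $|\mathcal P(X)|$ and the number of nodes below $X$ are at most $n_j^{O(1)}w^{O(\lambda)}$.

*Proof.* A node at depth $i$ has $(n_iw)^{O(1)}$ children, and $\prod_{i\ge j}n_i\le n_j^{1/\gamma}$. This bounds the number of nodes.

A small pattern has at most $4\log w$ variables in its support. By Observation 3.3, a leaf therefore has at most $((\log w)^{c_0}+1)^{4\log w}\,w^{12}=w^{O(\log\log w)}$ small patterns. ∎

**Lemma 7.2.** Given a node $X$ and a small pattern $e$ on $X$, we can construct a derivation of $e$ from $\mathcal P(X)$ in time $(nd)^{O(1)}w^{O(\lambda^2)}$.

*Proof.* We use induction from the leaves, where there is nothing to do. Let $X$ be an internal node of size $s$, with helper set $H$ and parameter $K$. Let $T'$ bound the sizes of the derivations at its children. We repeatedly use the following consequence of Lemma 4.2 and the induction hypothesis.

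> $(*)$ If $C$ is a child of $X$, and $v$ is a pattern on $C$ with $\mathrm{cs}(v)\le w^8\,2^K$, then $v$ has a derivation from $\mathcal P(C)$ of size $(sw)^{O(1)}\big(T'+(nd)^{O(1)}\big)$.

Write $e=u_0+v_0$, with $u_0$ on $X\setminus H$ and $v_0$ on $H$. For each of the at most $w^4$ patterns $u\le u_0$, we derive all the patterns in
$$\mathrm{Tab}(u)=\{u+b:b\in\mathcal P(H)\}$$
from $\mathcal P(X)$. We do this in increasing order of $\sum_iu_i$, and reuse the results. Once $\mathrm{Tab}(u)$ is available, so is $u+v$ for any $v$ on $H$ with $\mathrm{cs}(v)\le w^8\,2^K$: apply $(*)$ to $H$ and shift by $u$.

Fix $u\le u_0$ and $b\in\mathcal P(H)$. There are two cases.

*Case 1: $\mathrm{supp}(u)$ contains a reducible set $S$.* Shift the derivation of $S$ by $u-S+b$. This derives $u+b$ from patterns of the form
$$\underbrace{u-(S\setminus S')}_{u'}\;+\;\underbrace{b+(S'\cap H)}_{v},$$
where $S'\ne S$ is a $K$-subset of $H\cup S$. Since $S\setminus S'$ is nonempty, $u'$ is strictly below $u$, and $\mathrm{Tab}(u')$ is already available. The pattern $v$ is on $H$ and has cone size at most $w^4\,2^K$. So each of these $(sw)^{O(1)}$ patterns can be derived as above.

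*Case 2: $\mathrm{supp}(u)$ contains no reducible set.* Then $\mathrm{supp}(u)$ lies in some container $C$, which also contains $H$. Thus $u+b$ is a pattern on $C$ of cone size at most $w^8$. By $(*)$, it has a derivation from $\mathcal P(C)\subseteq\mathcal P(X)$.

Finally, we derive $e=u_0+v_0$ from $\mathrm{Tab}(u_0)$. The total size is at most
$$(sw)^{O(1)}\cdot|\mathcal P(H)|\cdot\big(T'+(nd)^{O(1)}\big).$$
At depth $j$, Lemma 7.1 bounds the product of the first two factors by $n_j^{O(1)}w^{O(\lambda)}$. Multiplying over the $O(\lambda)$ levels gives size $(nd)^{O(1)}w^{O(\lambda^2)}$.

The same recurrence bounds the number of recursive calls and calls to Lemma 4.2. The remaining work is polynomial in these quantities. ∎

### 7.2 From the table to a circuit

*Proof of Theorem 1.2.* Run Algorithm 2, and let $\mathcal P=\mathcal P([n])$. Define the vector
$$V(\mathbf y)=\big(f_b(\mathbf y)\big)_{b\in\mathcal P}.$$

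*Moving one coordinate.* Let $\ell_0,\dots,\ell_d$ be the Lagrange polynomials for the nodes $1,g,\dots,g^d$. For each $b\in\mathcal P$ and $i\in[n]$,
$$f_b(y_1,\dots,z\,y_i,\dots,y_n)=\sum_{j=0}^d\ell_j(z)\,f_{b+j\mathbf 1_i}(\mathbf y).$$
Each pattern $b+j\mathbf 1_i$ has cone size at most $w^4(d+1)$. By Lemmas 4.2 and 7.2, we can derive it from $\mathcal P$.

We thus obtain a circuit $\Gamma_i$ with divisions that maps $\mathbf y$, $V(\mathbf y)$ and $z$ to $V(y_1,\dots,z\,y_i,\dots,y_n)$. Its divisors are nonzero polynomials in $\mathbf y$.

*Moving all coordinates.* Choose a fresh random point $\mathbf p\in\Omega^n$. With high probability, no divisor of any $\Gamma_i$ vanishes at $\mathbf p$. Query the black box to obtain the constants $V(\mathbf p)$.

For $i=1,\dots,n$, apply $\Gamma_i$ with
$$\mathbf y=(x_1,\dots,x_{i-1},p_i,\dots,p_n)\qquad\text{and}\qquad z=x_i/p_i,$$
feeding it the vector produced by the previous step. At $\mathbf x=\mathbf p$ every step has $\mathbf y=\mathbf p$, so every divisor of the combined circuit is nonzero at $\mathbf p$. In particular, each substitution is valid, and the last step outputs $V(\mathbf x)$. The entry of $V(\mathbf x)$ at the zero pattern is $f(\mathbf x)$.

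We remove the divisions by Strassen's method [Str73]. Expand every gate as a power series in $\mathbf x-\mathbf p$, truncated at degree $nd$. Each divisor has a nonzero constant term, and $\deg f\le nd$. This gives a division-free circuit for $f$, larger by a factor of $\mathrm{poly}(n,d)$.

*Running time.* With exact linear algebra, the expected running time is $(nd)^{O(1)}w^{O(\lambda^2)}$. If $w^{\lambda^2}\le nw$, this is $(ndw)^{O(1)}$. Otherwise $\lambda^2\log w>\log(nw)=2^\lambda$, which implies $\lambda=O(\log\log w)$. In both cases the time is
$$(nd)^{O(1)}\,w^{O((\log\log w)^2)}.$$

*Error.* Stop the algorithm after $N$ steps, where $N$ is ten times the bound on the expected time. With exact linear algebra, this interrupts it with probability at most $1/10$.

The remaining errors arise in the rank computations, in Lemma 4.1, and in the choice of $\mathbf p$. Together these require at most $N$ nonzero polynomials, each of degree at most $ndN$, not to vanish at a random point. Each point is chosen after its polynomial has been determined. If $|\Omega|\ge10\,ndN^2$, the Schwartz–Zippel lemma bounds the total probability of such an error by $1/10$. ∎

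Corollary 1.3 follows by substituting the bounds on $w$.

### 7.3 Counting without the order

*Proof of Corollary 1.4.* Let $G$ have vertex set $[n]$. Let $\Phi_j=\sum_S\prod_{i\in S}x_i$, where $S$ ranges over the independent sets of $G[\{1,\dots,j\}]$.

Consider a prefix cut $(L,R)$ of this subgraph in the promised order. For each set of the form $N(S)\cap R$ with $S\subseteq L$, choose a minimal $S$ that produces it. Every vertex of $S$ then has a private neighbour in $R$. These edges form an induced matching across the cut, so $|S|\le t$. There are therefore at most $(n+1)^t$ such sets.

Group the monomials of $\Phi_j$ according to the neighbourhood in $R$ of their part in $L$. This writes $\Phi_j$ as a sum of at most $(n+1)^t$ products across the cut. By Nisan's characterization of ROABP width as the largest rank across a prefix cut [Nis91], $\Phi_j$ has an ROABP of width $(n+1)^t$.

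We have $\Phi_0=1$ and
$$\Phi_j=\Phi_{j-1}+x_j\cdot\Phi_{j-1}\big|_{x_i=0\text{ for all }i\in N(j)}.$$
So a circuit for $\Phi_{j-1}$ provides a black box for $\Phi_j$. Apply Theorem 1.2 for $j=1,\dots,n$, with error at most $1/(3n)$ each time. The size of each new circuit does not depend on the size of the previous one. Work modulo a prime that exceeds both $2^n$ and the field size required by the theorem, and output $\Phi_n(1,\dots,1)$. ∎

### Open questions

- Can ROABPs of polynomial width in an unknown order be reconstructed in polynomial time? An intermediate goal is time $\mathrm{poly}(n,d)\cdot w^{O(\log\log w)}$, which is the bound we obtain on the size of the table.
- Can a comparable running time be achieved with a more structured output, such as a multilinear branching program when $d=1$?
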